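\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The $p$-Stokes system with measure data in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady system for power-law fluids
\[ -\dv\big(|\E u|^{p-2}\E u\big)+\nabla\pi=\mu,\qquad \dv u=0, \]
in three dimensions, where $\mu$ is a finite vector measure. For every $2\le p\le3$ we construct a solution whose stress satisfies the optimal weak $L^{3/2}$ estimate. This is done in $\R^3$ for arbitrary $\mu$, and in bounded Lipschitz domains for compactly supported $\mu$. We also show that for $1<p\le4/3$, in contrast with the $p$-Laplace equation, the total mass of the force does not control $\E u$ even in measure.
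\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the solvability of
\begin{equation}\label{eq}
\left\{\begin{aligned}
-\dv A(\E u)+\nabla\pi&=\mu&&\text{in }\Omega,\\
\dv u&=0&&\text{in }\Omega,
\end{aligned}\right.
\qquad A(M)=|M|^{p-2}M,
\end{equation}
where $\E u=\frac12(\nabla u+\nabla u^{T})$ and $\mu$ is a finite $\R^3$-valued Radon measure. The set $\Omega$ is $\R^3$ or a bounded Lipschitz domain, and in the second case we require $u=0$ on $\partial\Omega$. By a \emph{solution} we mean a solenoidal field $u\in W^{1,1}_{\rm loc}$ such that $A(\E u)\in L^1_{\rm loc}$ and
\[ \int A(\E u):\E\varphi\,dx=\int\varphi\cdot d\mu\qquad\text{for all solenoidal }\varphi\in C_c^\infty(\Omega;\R^3). \]
We also allow forces $-\dv F$ with $F$ a real symmetric matrix field, in which case the right-hand side is $\int F:\E\varphi\,dx$.

If $F\in L^{p'}$, where $p'=p/(p-1)$, a solution is obtained by minimization. We call it the \emph{energy solution}. A measure corresponds to $F\in L^{3/2,\infty}$, see \eqref{F} below. Thus in a bounded domain the energy method applies to all measures exactly when $p>3$.

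For the scalar $p$-Laplace equation, existence with measure data is due to Boccardo and Gallou\"et \cite{BG}. In three dimensions the estimate
\[ \big\||\nabla u|^{p-1}\big\|_{L^{3/2,\infty}}\le c\,|\mu|(\Omega) \]
holds for all $1<p<3$, see \cite{B6}. The theory was extended to the $p$-Laplace system by Dolzmann, Hungerb\"uhler and M\"uller \cite{DHM}, and potential estimates for that system were proved by Kuusi and Mingione \cite{KM}. These works test the equation with truncations of the solution. A truncation of $u$ is not solenoidal, and its symmetric gradient is not controlled pointwise by $\E u$, so this approach does not apply to \eqref{eq}.

A second approach treats $F\in L^s$ with $s<p'$. For $p$-Laplace type systems and $s$ close to $p'$, estimates go back to Iwaniec and Sbordone \cite{IS} and Lewis \cite{Le}, and existence was proved by Bul\'\i\v cek and Schwarzacher \cite{BS}. Kinnunen and Zhou \cite{KZ} considered $p$ close to $2$. Colombo and Tione \cite{CT} showed that such estimates do not hold for all $s>1$. For fluids, Bul\'\i\v cek, Burczak and Schwarzacher \cite{BBS} allowed every $s>1$ when the stress law is asymptotically linear. M\^\i ndril\u a and Schwarzacher \cite{MS} treated power laws when $p'-s$ is sufficiently small, which reaches measures only for $p$ near $3$. To our knowledge, solvability of \eqref{eq} throughout the range $2<p<3$ has been open.

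We prove it here, and we show that a lower bound on $p$ is needed for the corresponding estimate.

\subsection{Existence for $2\le p\le 3$}
We begin with the whole space.

\begin{theorem}\label{thm1}
Let $2\le p\le3$ and $\Omega=\R^3$. For every finite vector measure $\mu$, system \eqref{eq} has a solution $u$ that belongs to $W^{1,m}_{\rm loc}$ for all $1\le m<3(p-1)/2$ and satisfies
\begin{equation}\label{main}
\big\||\E u|^{p-1}\big\|_{L^{3/2,\infty}(\Omega)}\le c\,|\mu|(\Omega)
\end{equation}
with $c=c(p)$.
\end{theorem}

The weak space cannot be replaced by $L^{3/2}_{\rm loc}$ when $\mu$ is a point force, because solenoidal fields in $W^{1,3}$ need not be bounded. In bounded domains the solution is obtained by mollifying the force.

\begin{theorem}\label{thm2}
Let $2\le p\le3$, let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let $\mu$ have compact support in $\Omega$. Let $u_k\in W_0^{1,p}(\Omega)$ be the energy solutions corresponding to standard mollifications of $\mu$. Then a subsequence converges in $W_0^{1,m}(\Omega)$, for all $1\le m<3(p-1)/2$, to a solution of \eqref{eq}. This solution satisfies \eqref{main} with $c$ depending only on $p$, $\Omega$ and $\dist(\supp\mu,\partial\Omega)$.
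\end{theorem}

The same proof gives a Calder\'on--Zygmund theorem with an explicit range below the duality exponent.

\begin{theorem}\label{thm3}
Let $2\le p\le3$ and $3/2\le s\le p'$. For every symmetric $F\in L^s(\R^3)$ there is a solution in $\R^3$ with force $-\dv F$ such that $\|A(\E u)\|_{L^s}\le c(p)\|F\|_{L^s}$.
\end{theorem}

\subsection{Failure of the estimate for $p\le4/3$}
For small $p$, incompressibility changes the answer.

\begin{theorem}\label{thm4}
Let $1<p\le4/3$ and let $\Omega\subset\R^3$ be a bounded Lipschitz domain. There are $c_0>0$ and $f_j\in C_c^\infty(\Omega;\R^3)$ with $\|f_j\|_{L^1}\to0$ whose energy solutions satisfy
\[ |\{x\in\Omega:|\E u_j(x)|>j\}|\ge c_0\qquad\text{for all }j. \]
\end{theorem}

We do not treat the range $4/3<p<2$, measures whose support meets $\partial\Omega$, higher dimensions, or uniqueness.

\subsection{New points and methods}
Let $P$ be the orthogonal projection onto symmetric gradients of solenoidal fields, and let $R=2P-I$. For $X=\E u$, the homogeneous system says that $RX=X$ and $RA(X)=-A(X)$. Both $X$ and $A(X)$ belong to the analytic family $|X|^{z-1}X$, so one can try to contradict these two identities by the Schwarz lemma. This use of complex powers is due to Rochberg and Weiss \cite{RW} and Iwaniec and Sbordone \cite{IS}, and it usually gives a small range of exponents.

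Two facts allow us to reach the exponent $3/2$. First, $R$ is a symmetric isometry of $L^2$. The relevant holomorphic function is therefore even and bounded by $1$ on the imaginary axis. Second, $R$ is an explicit average of planar Beurling transforms, in the spirit of the complex method of rotations of Iwaniec and Martin \cite{IM}. This gives a sufficiently good bound in $L^8$.

Since the problem is nonlinear, the resulting $L^s$ estimates cannot be interpolated directly. We pass to a modular estimate by truncating $X$ at two levels. That estimate yields both \eqref{main} and the compactness of approximate solutions.

Theorem \ref{thm4} rests on a separate observation. When $p\le4/3$, an arbitrarily small force can drive a unit flux through a thin tube, and the fluid must then return through the surrounding region.

\section{Preliminaries}

\subsection{The projection}
Let $\mathbb S$ be the space of complex symmetric $3\times3$ matrices, and let $\mathbb S_0$ be its trace-free subspace. We use the bilinear pairing $M:N=\sum M_{ij}N_{ij}$ and the norm $|M|^2=M:\overline M$. Norms and integrals without a specified domain are taken over $\R^3$.

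For a unit vector $\xi\in\R^3$ we have the orthogonal decomposition $\mathbb S_0=V_0\oplus V_1\oplus V_2$, where
\begin{gather*}
V_0=\mathbb C\,(3\xi\otimes\xi-I),\qquad V_1=\{\xi\otimes v+v\otimes\xi:v\cdot\xi=0\},\\
V_2=\{M\in\mathbb S_0:M\xi=0\}.
\end{gather*}
Let $P$ be the Fourier multiplier, homogeneous of degree zero, whose symbol is the orthogonal projection of $\mathbb S$ onto $V_1$:
\[ M\mapsto\xi\otimes v+v\otimes\xi,\qquad v=M\xi-(\xi\cdot M\xi)\xi. \]
The symbol is smooth, real and even. Hence $P$ preserves real fields, is symmetric, and is bounded on $L^s$ and $L^{s,\infty}$ for $1<s<\infty$. Its range in $L^s$ consists of the fields $\E u$ with $\nabla u\in L^s$ and $\dv u=0$. The formula for the symbol also gives
\begin{equation}\label{Pfacts}
P(\pi I)=0,\qquad \|\nabla PM\|_{s}\le c\|\dv M\|_{s}.
\end{equation}

Let $G$ be the fundamental matrix of the linear Stokes system. For a finite measure $\mu$ put $F_\mu=2\E(G*\mu)$. The forces $\mu$ and $-\dv F_\mu$ agree on solenoidal test fields, and
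\begin{equation}\label{F}
|F_\mu(x)|\le c\int\frac{d|\mu|(y)}{|x-y|^2},\qquad \|F_\mu\|_{L^{3/2,\infty}}\le c\,|\mu|(\R^3).
\end{equation}

\subsection{An explicit bound for the reflection}
We use the following theorem of Ba\~nuelos and Janakiraman \cite{BJ}: the Beurling transform, which is the multiplier $\bar\zeta/\zeta$ on $\mathbb C$, has norm at most $\sqrt{2s(s-1)}$ on $L^s(\mathbb C;\mathbb C)$ for $s\ge2$. By the Marcinkiewicz--Zygmund theorem, the same bound holds for functions with values in a complex Hilbert space.

\begin{lemma}\label{lemR}
Let $R=2P-I$. If $|x|\le3/8$ and $1/s=1/2+x$, then the norm of $R$ on $L^s(\R^3;\mathbb S_0)$ is at most $e^{12|x|}$.
\end{lemma}

\begin{proof}
\textit{Step 1.} For an oriented orthonormal frame $g=(e_1,e_2,e_3)$ set $m=(e_1+ie_2)/\sqrt2$ and
\[ E_0=\frac{3e_3\otimes e_3-I}{\sqrt6},\qquad E_1=\frac{m\otimes e_3+e_3\otimes m}{\sqrt2},\qquad E_2=m\otimes m. \]
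The matrices $E_0,E_1,E_2,\overline E_1,\overline E_2$ form an orthonormal basis of $\mathbb S_0$. Define
\begin{gather*}
L_gM=12(M:E_1)E_1+4\sqrt6\,\big[(M:E_0)E_2+(M:E_2)E_0\big],\\
b_g(\xi)=\frac{\xi\cdot\overline m}{\xi\cdot m},\qquad N(\xi)=\int b_g(\xi)L_g\,dg,
\end{gather*}
where $dg$ is the invariant probability measure on frames. The operator $L_g$ on $\mathbb S_0$ is symmetric for the bilinear pairing and has trace zero. Its squared Hilbert--Schmidt norm is $144+96+96=336$. We claim that
\begin{equation}\label{rep}
\text{the symbol of $R$ on $\mathbb S_0$ is }-\tfrac15I-N(\xi).
\end{equation}

The operator $N(\xi)$ commutes with rotations about $\xi$. These act on $\mathbb S_0$ with the five distinct characters $e^{ik\phi}$, $|k|\le2$, and $V_k$ is the sum of the eigenspaces for $\pm k$. The bilinear pairing couples these two eigenspaces and $N(\xi)$ is symmetric. Hence $N(\xi)$ is a scalar $\lambda_k$ on $V_k$.

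Thus $\lambda_k$ is the average of $b_g(\xi)\,L_gM:M$ over $g$ and over a real orthonormal basis $\{M\}$ of $V_k$, where
\[ L_gM:M=12(M:E_1)^2+8\sqrt6\,(M:E_0)(M:E_2). \]
The product $b_gL_g$ does not change when the frame is rotated about $e_3$. So we may assume that $\xi=\sigma e_1+te_3$ with $\sigma=\sqrt{1-t^2}$. Then $b_g(\xi)=1$, and $t$ is uniformly distributed on $[-1,1]$. With $\xi^\perp=te_1-\sigma e_3$, the pairings are
\[
\begin{array}{c|ccc}
M&M:E_0&M:E_1&M:E_2\\ \hline
(3\xi\otimes\xi-I)/\sqrt6&(3t^2-1)/2&3\sigma t/\sqrt6&3\sigma^2/(2\sqrt6)\\
(\xi\otimes\xi^\perp+\xi^\perp\otimes\xi)/\sqrt2&-\sqrt3\,\sigma t&(t^2-\sigma^2)/\sqrt2&\sigma t/\sqrt2\\
(\xi\otimes e_2+e_2\otimes\xi)/\sqrt2&0&it/\sqrt2&i\sigma/\sqrt2
\end{array}
\]
Write $\langle\cdot\rangle$ for the mean in $t$. Since $\langle t^2\rangle=1/3$ and $\langle\sigma^2t^2\rangle=2/15$,
\[ \lambda_0=\langle36\sigma^2t^2-6\sigma^2\rangle=\tfrac45,\qquad
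\lambda_1=\langle3(t^2-\sigma^2)^2-12\sigma^2t^2-3t^2\rangle=-\tfrac65. \]
The trace condition $\lambda_0+2\lambda_1+2\lambda_2=0$ gives $\lambda_2=4/5$. So $-\frac15I-N(\xi)$ equals $1$ on $V_1$ and $-1$ on $V_0\oplus V_2$, which is \eqref{rep}.

\textit{Step 2.} The multiplier $B_g$ with symbol $b_g$ is the Beurling transform in the planes orthogonal to $e_3$. Its norm on $L^8(\R^3;\mathbb S_0)$ is therefore at most $\sqrt{112}$. Since $SO(3)$ acts irreducibly on $\mathbb S_0$, Schur's lemma gives
\[ \int|L_gM|^2\,dg=\tfrac{336}5|M|^2. \]
By Jensen's inequality, $\int\|L_gY\|_{8/7}\,dg\le\sqrt{336/5}\,\|Y\|_{8/7}$. Hence, if $\|X\|_8=\|Y\|_{8/7}=1$, then \eqref{rep} yields
\[ \Big|\int RX:Y\,dx\Big|\le\frac15+\int\|B_gX\|_8\|L_gY\|_{8/7}\,dg
\le\frac15+\sqrt{\frac{112\cdot336}5}<87<e^{9/2}. \]
This bounds $R$ on $L^8$ and, by symmetry, on $L^{8/7}$. As $R$ is an isometry of $L^2$, the Riesz--Thorin theorem finishes the proof.
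\end{proof}

\section{Estimates below the duality exponent}

In this section and the next we assume $2\le p\le3$. For a real trace-free symmetric field $X$ we define its \emph{defect} by
\[ \D(X)=|(I-P)X|^{p-1}+|PA(X)|. \]
The boundedness of $P$ gives
\begin{equation}\label{triv}
\|\D(X)\|_s\le c\|A(X)\|_s\qquad\text{for }1<s<\infty.
\end{equation}
Our main estimate is the converse.

\begin{proposition}\label{prop1}
There are $\delta\in(0,1/10]$ and $c$, depending only on $p$, such that
\[ \|A(X)\|_s\le c\|\D(X)\|_s \]
whenever $3/2-\delta\le s\le p'+\delta$ and $A(X)\in L^s$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $s_j\to s\in[3/2,p']$ and fields $X_j$ with $\|A(X_j)\|_{s_j}=1$ and $\|\D(X_j)\|_{s_j}\to0$. By density we may take the $X_j$ to be simple functions. Put $r_j=s_j(p-1)$, so that $\|X_j\|_{r_j}=1$, and define
\[ X_{j,\zeta}=|X_j|^{r_j\zeta-1}X_j,\qquad h_j(z)=\int RX_{j,1/2+z}:X_{j,1/2-z}\,dx, \]
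with $X_{j,\zeta}=0$ where $X_j=0$. The function $h_j$ is entire, and it is even because $R$ is symmetric. Since $\|X_{j,\zeta}\|_{1/\operatorname{Re}\zeta}=1$, Lemma \ref{lemR} gives
\[ |h_j(z)|\le e^{12|\operatorname{Re}z|}\qquad\text{for }|\operatorname{Re}z|\le3/8. \]
Moreover $X_{j,1/r_j}=X_j$ and $X_{j,1/s_j}=A(X_j)$. By H\"older's inequality,
\[ \big|h_j(\tfrac1{r_j}-\tfrac12)-1\big|\le2\|(I-P)X_j\|_{r_j},\qquad
\big|h_j(\tfrac1{s_j}-\tfrac12)+1\big|\le2\|PA(X_j)\|_{s_j}, \]
and both right-hand sides tend to zero.

Montel's theorem provides an even holomorphic function $h$ on $\{|\operatorname{Re}z|<3/8\}$ with $|h(z)|\le e^{12|\operatorname{Re}z|}$ and
\[ h(x_1)=1,\quad h(x_2)=-1,\qquad x_1=\Big|\frac1{s(p-1)}-\frac12\Big|,\quad x_2=\frac1s-\frac12. \]
The inequalities $p\ge2$ and $3/2\le s\le p'$ imply $0\le x_1\le x_2\le1/6$. As $h(x_1)\ne h(x_2)$, we have $x_1<x_2$.

On the strip $0<\operatorname{Re}z<3/8$, the function $e^{-12z}h(z)$ has modulus at most $1$. Its modulus at $x_2$ is less than $1$, and hence this holds throughout the strip. Therefore
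\[ v(z)=\operatorname{Re}\frac{1-e^{-12z}h(z)}{1+e^{-12z}h(z)} \]
is positive and harmonic there. The map $z\mapsto\tan(4\pi z/3)$ sends the strip conformally onto the right half-plane. By Harnack's inequality in the half-plane,
\[ \omega(x)=\frac{v(x)}{\tan(4\pi x/3)} \]
is nonincreasing on $(0,3/8)$.

If $x_1>0$, then $v(x_1)=\tanh(6x_1)$, so $\omega(x_1)\le9/(2\pi)$. If $x_1=0$, then evenness gives $h(x)=1+O(x^2)$. Thus $v(x)=6x+O(x^2)$ and $\omega(0+)=9/(2\pi)$. In both cases $\omega(x_2)\le9/(2\pi)<3/2$. On the other hand,
\[ \omega(x_2)=\frac{\coth(6x_2)}{\tan(4\pi x_2/3)}\ge\frac{\coth1}{\tan(2\pi/9)}>\frac{1.31}{0.84}>\frac32. \]
This is a contradiction.
\end{proof}

From now on we fix
\[ q=\tfrac32-\delta,\qquad\bar q=p'+\delta,\qquad r=q(p-1),\qquad\Phi(t)=\min\{t^q,t^{\bar q}\}. \]
Since $\delta\le1/10$, we have $r>1$ and $\bar q\le3q/2$.

\begin{proposition}\label{prop2}
If $X\in L^p$ is real, symmetric and trace-free, then
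\[ \int\Phi\big(|A(X)|/\lambda\big)\,dx\le c(p)\int\Phi\big(\D(X)/\lambda\big)\,dx\qquad\text{for all }\lambda>0. \]
\end{proposition}

\begin{proof}
By homogeneity we may take $\lambda=1$. Let $q_-=5/4$, $q_+=3$ and $\phi(t)=\min\{t^{q_-},t^{q_+}\}$. Write $S=A(X)$ and
\[ \alpha(\tau)=\int\phi(e^{-\tau}|S|)\,dx,\qquad\beta(\tau)=\int\phi(e^{-\tau}\D(X))\,dx. \]

\textit{Step 1.} We show that for $a<b$ and $s\in[q,\bar q]$,
\begin{equation}\label{window}
\int_a^be^{s\tau}\alpha\,d\tau\le c\Big(e^{sa}\alpha(a)+e^{sb}\alpha(b)+\int_a^be^{s\tau}\beta\,d\tau\Big),
\end{equation}
with $c=c(p)$. Let $X_-$, $X_0$ and $X_+$ be the restrictions of $X$ to the sets $\{|S|\le e^a\}$, $\{e^a<|S|\le e^b\}$ and $\{|S|>e^b\}$. These sets are disjoint, so
\[ \D(X_0)\le c\big(\D(X)+\D(X_-)+\D(X_+)\big). \]
For $a\le\tau\le b$ put $\gamma(\tau)=e^{-q_+(\tau-a)}\alpha(a)+e^{q_-(b-\tau)}\alpha(b)$. Chebyshev's inequality and \eqref{triv} give
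\[
|\{\D(X_0)>e^\tau\}|\le c
\begin{cases}
e^{q_-(a-\tau)}\alpha(a)&\text{if }\tau<a,\\
\beta(\tau)+\gamma(\tau)&\text{if }a\le\tau\le b,\\
e^{-q_+(\tau-b)}\alpha(b)&\text{if }\tau>b.
\end{cases}
\]
In the first and third lines we applied \eqref{triv} to $X_0$, with exponents $q_-$ and $q_+$ respectively. In the second we applied it to $X_-$ with exponent $q_+$ and to $X_+$ with exponent $q_-$.

Integrating against $e^{s\tau}d\tau$ bounds $\|\D(X_0)\|_s^s$ by the right-hand side of \eqref{window}. By Proposition \ref{prop1}, the same bound holds for $\|A(X_0)\|_s^s$. Finally,
\[ \alpha(\tau)\le\int\phi(e^{-\tau}|A(X_0)|)\,dx+\gamma(\tau)\qquad\text{for }a\le\tau\le b, \]
and $\int_\R e^{s\tau}\phi(e^{-\tau}t)\,d\tau\le ct^s$. This proves \eqref{window}.

\textit{Step 2.} Let $L\ge1$. Define $\psi$ by requiring that $\psi(0)=0$, that $\psi'=\bar q$ on $(-\infty,0]$, that $\psi'=q$ on $[L^2,\infty)$, and that $\psi'$ be affine in between. Then $|\psi''|\le L^{-2}$. Hence, on $[a,a+L]$, the weight $W=e^\psi$ is comparable to $W(a)e^{\psi'(a)(\tau-a)}$ with absolute constants.

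Apply \eqref{window} with $b=a+L$ and $s=\psi'(a)$, multiply by $W(a)e^{-sa}$, and integrate over $a\in\R$. We get
\[ L\int_\R W\alpha\,d\tau\le c\int_\R W\alpha\,d\tau+cL\int_\R W\beta\,d\tau, \]
where $c$ does not depend on $L$. Fix $L=2c$.

Since $W(\tau)$ is comparable to $\Phi(e^\tau)$ and $q_-<q<\bar q<q_+$, the integral $\int_\R W(\tau)\phi(e^{-\tau}t)\,d\tau$ is comparable to $\Phi(t)$. So $\int W\alpha$ and $\int W\beta$ are comparable to $\int\Phi(|S|)$ and $\int\Phi(\D(X))$. The first of these is finite because $\Phi(t)\le t^{p'}$. We can therefore absorb it, and the proposition follows.
\end{proof}

\begin{corollary}\label{split}
Let $X_j\in L^p$ be real, symmetric and trace-free. Suppose that $\D(X_j)\le D_j'+D_j''$, where $D_j'\ge0$ is bounded in $L^{\bar q}$ and $D_j''\ge0$ tends to zero in $L^q$. Then there are sets $G_j$ such that $A(X_j)1_{G_j}$ is bounded in $L^{\bar q}$ and $A(X_j)1_{\R^3\setminus G_j}\to0$ in $L^q$.
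\end{corollary}

\begin{proof}
Choose $\lambda_j\to\infty$ with $\lambda_j^{\bar q-q}\|D_j''\|_q^q$ bounded. By Proposition \ref{prop2},
\[ \sup_j\int\min\big\{|A(X_j)|^{\bar q},\lambda_j^{\bar q-q}|A(X_j)|^q\big\}\,dx<\infty. \]
Take $G_j=\{|A(X_j)|\le\lambda_j\}$.
\end{proof}

\section{Existence of solutions}

\subsection{Localization and compactness}

\begin{lemma}\label{loc}
Let $B$ be a ball, let $\eta\in C_c^\infty(B)$ with $0\le\eta\le1$, and put $\theta=\eta^{p-1}$. Let $u\in W^{1,p}(B)$ be a solution in $B$ with force $-\dv F$, where $F\in L^{p'}(B)$. Then
\[ \D(\eta\E u)\le|P(\theta F)|+H,\qquad
\|H\|_q+\|H\|_{3q/2}\le c\big(\|u\|_{W^{1,r}(B)}^{p-1}+\|F\|_{L^q(B)}\big), \]
with $c=c(p,B,\eta)$.

If $(u_k,F_k)$ are such pairs, with $u_k$ bounded in $W^{1,r}(B)$ and $F_k$ convergent in $L^q(B)$, then $(I-P)(\eta\E u_k)$ is precompact in $L^r(\R^3)$ and $PA(\eta\E u_k)$ is precompact in $L^q(\R^3)$.
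\end{lemma}

\begin{proof}
The field $\eta u-\nabla\Delta^{-1}(\nabla\eta\cdot u)$ is solenoidal. Hence
\[ (I-P)(\eta\E u)=(I-P)\Big[\nabla^2\Delta^{-1}(\nabla\eta\cdot u)-\tfrac12(\nabla\eta\otimes u+u\otimes\nabla\eta)\Big]. \]
By the Sobolev and Rellich theorems, the right-hand side defines an operator on $W^{1,r}(B)$ that is bounded into $L^{3r/2}$ and compact into $L^r$.

By the standard construction of the pressure, there is $\pi$ such that $T=A(\E u)-F-\pi I$ satisfies
\[ \dv T=0\ \text{ in }B,\qquad\|T\|_{L^q(B)}\le c\|A(\E u)-F\|_{L^q(B)}. \]
By \eqref{Pfacts} we have $PA(\eta\E u)=P(\theta F)+P(\theta T)$. Since $\theta\in C_c^1(B)$ and $\dv(\theta T)=T\nabla\theta$, \eqref{Pfacts} also gives
\[ \|P(\theta T)\|_{W^{1,q}(\R^3)}\le c\|T\|_{L^q(B)}. \]
In addition, $|P(\theta T)(x)|\le c|x|^{-3}\|T\|_{L^q(B)}$ for large $|x|$. So $T\mapsto P(\theta T)$ is bounded into $L^{3q/2}$ and compact into $L^q$. Both assertions follow.
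\end{proof}

\begin{proposition}\label{comp}
Let $O\subset\R^3$ be open. Let $u_k\in W^{1,p}_{\rm loc}(O)$ be solutions with forces $-\dv F_k$, where $F_k\in L^{p'}_{\rm loc}(O)$. If $u_k\rightharpoonup u$ in $W^{1,r}_{\rm loc}(O)$ and $F_k\to F$ in $L^q_{\rm loc}(O)$, then $\E u_k\to\E u$ locally in measure, and $u$ is a solution with force $-\dv F$.
\end{proposition}

\begin{proof}
It suffices to argue along a subsequence. We may assume that
\[ A(\E u_k)\rightharpoonup\overline S,\qquad\min\{|\E u_k-\E u|,1\}\rightharpoonup d\qquad\text{in }L^q_{\rm loc}(O). \]
Let $x_0$ be a Lebesgue point of $d$, of $\E u$ in the $L^r$ sense, and of $\overline S$ in the $L^q$ sense. We show that $d(x_0)=0$.

Fix a nonzero $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$, and set
\[ Z_{k,\rho}(y)=\eta(y)\,\E u_k(x_0+\rho y),\qquad Z=\eta\,\E u(x_0),\qquad S=\eta^{p-1}\overline S(x_0). \]
Fix $\rho$ and let $k\to\infty$. Then $Z_{k,\rho}$ and $A(Z_{k,\rho})$ converge weakly in $L^r$ and $L^q$. By Lemma \ref{loc}, $(I-P)Z_{k,\rho}$ and $PA(Z_{k,\rho})$ converge strongly. As $\rho\to0$, the two weak limits tend to $Z$ in $L^r$ and to $S$ in $L^q$.

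We can therefore choose a diagonal sequence $Z_j=Z_{k_j,\rho_j}\in L^p$ such that
\begin{gather}
(I-P)Z_j\to(I-P)Z\ \text{ in }L^r,\qquad PA(Z_j)\to PS\ \text{ in }L^q,\label{d1}\\
\liminf_{j\to\infty}\int\min\{|Z_j-Z|,1\}\,dy\ge d(x_0)\int\eta\,dy.\label{d2}
\end{gather}
We can also arrange that $Z_j\to Z$ and $A(Z_j)\to S$ when tested against each member of a countable dense subset of $C(\overline B_1)$.

The fields $Z$ and $S$ are bounded and compactly supported, so \eqref{d1} allows us to apply Corollary \ref{split}. Put $Y_j=Z_j1_{G_j}$. Then $A(Y_j)$ is bounded in $L^{\bar q}$, while $Y_j-Z_j\to0$ in $L^r$ and $A(Y_j)-A(Z_j)\to0$ in $L^q$. It follows that $Y_j\rightharpoonup Z$ in $L^p$ and $A(Y_j)\rightharpoonup S$ in $L^{p'}$.

The convergences \eqref{d1} also hold for $Y_j$. Since $q<p'<\bar q$, H\"older's inequality improves them to strong convergence in $L^p$ and $L^{p'}$. Hence
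\[ \int A(Y_j):Y_j=\int PA(Y_j):Y_j+\int A(Y_j):(I-P)Y_j\longrightarrow\int S:Z, \]
and so
\[ \|Y_j-Z\|_p^p\le c\int\big(A(Y_j)-A(Z)\big):(Y_j-Z)\,dy\longrightarrow0. \]
Thus $Z_j\to Z$ in measure, and \eqref{d2} gives $d(x_0)=0$.

We conclude that $d=0$ almost everywhere, which is the asserted convergence in measure. Vitali's theorem gives $A(\E u_k)\to A(\E u)$ in $L^1_{\rm loc}$, and we can pass to the limit in the equation.
\end{proof}

\subsection{Proof of the existence theorems}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm3}]
Let $F$ be real and symmetric with $\int\Phi(|F|)\,dx<\infty$. Put $F_k=F1_{\{1/k<|F|<k\}}\in L^{p'}$. Let $X_k$ minimize $\int(|X|^p/p-F_k:X)\,dx$ among the real fields in $P(L^p)$.

Then $PA(X_k)=PF_k$, so $X_k=\E u_k$ for a solution $u_k$ with force $-\dv F_k$, and $\D(X_k)=|PF_k|$. We apply Proposition \ref{prop2}, followed by Marcinkiewicz interpolation for $P$ between $L^{5/4}$ and $L^3$. This gives
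\begin{equation}\label{mod}
\int\Phi\big(|A(\E u_k)|/\lambda\big)\,dx\le c\int\Phi(|F|/\lambda)\,dx\qquad\text{for all }\lambda>0.
\end{equation}
After subtracting rigid motions, Korn's inequality shows that $u_k$ is bounded in $W^{1,r}_{\rm loc}$. By Proposition \ref{comp}, a subsequence converges to a solution $u$ with force $-\dv F$. By Fatou's lemma, $u$ also satisfies \eqref{mod}.

If $F\in L^s$ with $3/2\le s\le p'$, integrating \eqref{mod} against $\lambda^{s-1}d\lambda$ proves Theorem \ref{thm3}.

If $F=F_\mu$, then \eqref{F} and the inequalities $q<3/2<\bar q$ bound the right-hand side of \eqref{mod} by $c(|\mu|(\R^3)/\lambda)^{3/2}$. The left-hand side, written for $u$, is at least $|\{|A(\E u)|>\lambda\}|$. This proves \eqref{main}, and Korn's inequality gives the stated Sobolev regularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $K=\{x\in\Omega:\dist(x,\partial\Omega)\ge\frac12\dist(\supp\mu,\partial\Omega)\}$. For symmetric $F\in L^{p'}(\Omega)$, let $u\in W_0^{1,p}(\Omega)$ be the energy solution with force $-\dv F$, extended by zero. Set
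\[ [F]=\|F\|_{L^q(\Omega)}+\|F\|_{L^{p'}(\Omega\setminus K)},\qquad\Lambda=\|A(\E u)\|_{L^q(\Omega)}+[F]. \]

\textit{Step 1.} Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ near $K$ and $1-\chi\in C_c^\infty(\Omega)$. We claim that
\begin{equation}\label{bdry}
\int_\Omega\chi^6|\E u|^p\,dx\le c\Lambda^{p'}.
\end{equation}
Since $p\le3r/2$, the Korn and Sobolev inequalities give
\[ \|u\|_{L^p}\le c\|u\|_{W^{1,r}}\le c\Lambda^{1/(p-1)}. \]
Let $w=\curl(-\Delta)^{-1}u$. Then $\curl w=u$ and $\|w\|_{W^{1,p}(\Omega)}\le c\|u\|_{L^p}$. The field
\[ \varphi=u-\curl\big((1-\chi^6)w\big)=\chi^6u+\nabla\chi^6\times w \]
is solenoidal, belongs to $W_0^{1,p}(\Omega)$ and vanishes near $K$. It satisfies
\[ |\E\varphi-\chi^6\E u|\le c\chi^4(|u|+|w|+|\nabla w|). \]
Testing with $\varphi$ and using Young's inequality, together with $4p'\ge6$, proves \eqref{bdry}.

\textit{Step 2.} We claim that $\|A(\E u)\|_{L^q(\Omega)}\le c[F]$. Otherwise, by homogeneity, there are energy solutions $u_k$ with $\|A(\E u_k)\|_{L^q(\Omega)}=1$ and $[F_k]\to0$. Along a subsequence, $u_k\rightharpoonup u$ in $W_0^{1,r}(\Omega)$. By Proposition \ref{comp}, $\E u_k\to\E u$ in measure and $u$ is a solution with zero force.

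Cover $\supp(1-\chi)$ by finitely many balls whose doubles lie in $\Omega$. On each of them we apply Lemma \ref{loc} and Corollary \ref{split}, recalling that $\bar q\le3q/2$. Together with \eqref{bdry}, this writes $A(\E u_k)$ as the sum of a sequence bounded in $L^{p'}(\Omega)$ and a sequence tending to zero in $L^q(\Omega)$.

Consequently $A(\E u_k)\to A(\E u)$ in $L^q(\Omega)$, and $\E u\in L^p(\Omega)$. Korn's inequality for the zero extension gives $u\in W_0^{1,p}(\Omega)$. So $u$ is the energy solution with zero force, and $u=0$. This contradicts $\|A(\E u)\|_{L^q}=1$.

\textit{Step 3.} Let $\mu_k$ be the mollifications of $\mu$ and $F_k=F_{\mu_k}$. For large $k$, \eqref{F} gives
\[ [F_k]+\|F_k\|_{L^{3/2,\infty}}\le c|\mu|(\Omega), \]
and $F_k\to F_\mu$ in $L^q(\Omega)$. By Step 2 and Lemma \ref{loc}, for each interior cutoff $\eta$ we have $\|\D(\eta\E u_k)\|_{L^{3/2,\infty}}\le c|\mu|(\Omega)$.

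As in the previous proof, Proposition \ref{prop2} gives the same bound for $A(\eta\E u_k)$. Combined with \eqref{bdry} and $p'\ge3/2$, this proves \eqref{main} for $u_k$, uniformly in $k$. Along a subsequence, Proposition \ref{comp} gives a solution $u$ with $\E u_k\to\E u$ in measure. The uniform bound and Korn's inequality give convergence in $W_0^{1,m}$, and Fatou's lemma gives \eqref{main} for $u$.
\end{proof}

\section{Failure of the estimate for small $p$}

\subsection{An auxiliary lemma}
The next lemma is a version of a classical result on roots of smooth functions, see \cite{CJS}.

\begin{lemma}\label{root}
Let $1<p<2$, let $k>1/(p-1)$ be an integer, and let $Q$ be a box. Then $M\mapsto A(M)$ is continuous from $C^k(\overline Q)$ to $W^{1,1}(Q)$, and it is bounded on bounded sets.
\end{lemma}

\begin{proof}
Let $g$ range over a bounded subset of $C^k$ on an interval, and let $0<t\le1$. Divide the interval into $O(t^{-1/k})$ pieces of length at most $t^{1/k}$. On each piece, the Taylor polynomial $T$ of degree $k-1$ satisfies $\sup|g-T|+\int|g'-T'|\le ct$. Since $T$ has at most $k$ intervals of monotonicity, each piece contributes at most $ct$ to $\int_{\{|g|\le t\}}|g'|$. Thus
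\[ \int_{\{|g|\le t\}}|g'|\le ct^{1-1/k}. \]
We apply this to the entries $M_{ij}$ along coordinate lines. Using $|M|^{p-2}\le|M_{ij}|^{p-2}$ and summing over dyadic values of $|M_{ij}|$, we get
\[ \int_{Q\cap\{0<|M|\le t\}}|M|^{p-2}|\nabla M|\,dx\le ct^{p-1-1/k}. \]
Approximating $A(M)$ by $(|M|^2+\varepsilon)^{(p-2)/2}M$ now shows that $A(M)\in W^{1,1}(Q)$, with the asserted bound. Continuity follows because the last display is uniformly small for small $t$ and $A$ is smooth away from zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}
After a translation and a dilation we may assume that $B_4\subset\Omega$. Write $x=(x',x_3)$, let $a_\pm=\pm e_3$, and let $\ell$ be the segment joining $a_-$ and $a_+$. By homogeneity it suffices to find $c_0>0$ and forces of arbitrarily small $L^1$ norm whose energy solutions satisfy $|\{|\E u|>1/2\}|\ge c_0$.

\textit{Step 1: the velocity.} Let $K(x)=x/(4\pi|x|^3)$. Choose a field $V$ that is compactly supported in $B_4$, is smooth and solenoidal away from $a_\pm$, and equals $\pm K(\cdot-a_\pm)$ in $B_{1/2}(a_\pm)$. Such a field is obtained by cutting off the two poles and correcting the divergence, which is possible because their fluxes cancel.

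Take $w\in C_c^\infty(\R^2)$ supported in the unit disc and $h\in C_c^\infty(-1,1)$, both with integral one. Let $K_1$ be a smooth field with $\dv K_1=w(x')h(x_3)$ and $K_1=K$ outside $B_2$. For small $\varepsilon>0$, let $V_\varepsilon$ be obtained from $V$ by replacing $K$ with $\varepsilon^{-2}K_1(\cdot/\varepsilon)$ near each pole. Define
\[ U=V_\varepsilon+\varepsilon^{-2}w(x'/\varepsilon)\Big(\int_{(x_3-1)/\varepsilon}^{(x_3+1)/\varepsilon}h(t)\,dt\Big)e_3. \]
The divergences of the two terms cancel. So $U\in C_c^\infty(\Omega)$ is solenoidal, and $U=V$ where $\dist(x,\ell)\ge3\varepsilon$.

\textit{Step 2: the force.} Let $\zeta$ be a smooth cutoff with values in $[0,1]$ that is radial about each pole. We take it equal to $1$ for $\varepsilon\le|x-a_\pm|\le1/4$ and supported in $\{\varepsilon/2\le|x-a_\pm|\le1/2\}$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ where $\dist(x,\ell)\le3\varepsilon$ and to $0$ where $\dist(x,\ell)\ge4\varepsilon$. Both gradients can be taken to be $O(1/\varepsilon)$. Set
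\[ \Sigma=\zeta A(\E V),\qquad f=-\dv\big[\chi\,(A(\E U)-\Sigma)\big]. \]

Cover $\supp\chi$ by translates along $\ell$ of the box $(-5\varepsilon,5\varepsilon)^2\times(0,\varepsilon)$, with disjoint interiors, and rescale each box by the factor $1/\varepsilon$. In the new variables, $\varepsilon^3\E U$ is bounded in $C^k$ and $\varepsilon^{3(p-1)}\Sigma$ is bounded in $C^1$, uniformly in $\varepsilon$ and in the box.

Discard the $O(\varepsilon^{-1/2})$ boxes lying within distance $\varepsilon^{1/2}$ of a pole. On the remaining $2/\varepsilon+o(1/\varepsilon)$ boxes, these two fields converge uniformly to $\E(we_3)$ in $C^k$ and to $0$ in $C^1$. Also, $\dv A(\E(we_3))=2^{-p/2}(\Delta_pw)e_3$. Lemma \ref{root}, which also bounds the contribution of the discarded boxes, yields
\begin{equation}\label{force}
\|f\|_{L^1}\le\varepsilon^{4-3p}\big(2\|\Delta_pw\|_{L^1(\R^2)}+o(1)\big)\qquad\text{as }\varepsilon\to0.
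\end{equation}

If $p<4/3$, this tends to zero. If $p=4/3$, then $|x'|^{-2}$ is $p$-harmonic in $\R^2\setminus\{0\}$. Multiply it by smooth cutoffs of fixed shape at the scales $\kappa$ and $1$. By scaling and Lemma \ref{root}, the $p$-Laplacian of the product has $L^1$ norm independent of small $\kappa$. Its integral is comparable to $\log(1/\kappa)$. Normalizing it gives a function $w$ with $\|\Delta_pw\|_{L^1}$ as small as we wish. In both cases, \eqref{force} can be made arbitrarily small.

\textit{Step 3: the solution.} Let $u$ be the energy solution with force $f$. The field $\dv\Sigma$ is radial about each pole, so it is a gradient. Hence, for every solenoidal $\varphi\in W_0^{1,p}(\Omega)$,
\[ \int\big(A(\E U)-A(\E u)\big):\E\varphi\,dx=\int\Theta:\E\varphi\,dx,\qquad
\Theta=(1-\chi)(1-\zeta)A(\E V). \]
Where $\Theta\ne0$ we have $U=V$ and $|x-a_\pm|\ge1/4$. So $\Theta$ and $\E U$ are bounded there, independently of $w$ and $\varepsilon$.

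Put $J=(A(\E U)-A(\E u)):(\E U-\E u)\ge0$. On the set where $\Theta\ne0$, the quantity $J$ grows superlinearly in $|\E u|$. Therefore $|\Theta||\E U-\E u|\le J/2+c$. Taking $\varphi=U-u$ gives
\[ \int_\Omega J\,dx\le C_0, \]
with $C_0$ independent of $w$ and $\varepsilon$.

For small $\rho$, consider the set
\[ \{\rho<|x-a_+|<2\rho,\ \dist(x,\ell)>3\varepsilon\}. \]
On it, $|\E U|$ is comparable to $\rho^{-3}$, so $J\ge c\rho^{-3p}$ wherever $|\E u|\le1$. That part of the set has measure at most $cC_0\rho^{3p}$. Since $p>1$, we can fix $\rho$, independently of $w$ and $\varepsilon$, such that $|\{|\E u|>1\}|\ge2\rho^3$ for all small $\varepsilon$.

Finally, mollify $f$. This does not increase its $L^1$ norm. It changes $u$ arbitrarily little in $W^{1,p}$, because the mollifications converge to $f$ in $W^{-1,p'}$. We obtain smooth compactly supported forces with the required property for $c_0=\rho^3$. \qed

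\end{document}
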